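\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs,tabularx}
\usepackage{enumitem}
\setlist{nosep}
\usepackage{hyperref}

\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Ffrak}{\mathfrak{F}}
\newcommand{\Nfrak}{\mathfrak{N}}
\newcommand{\Nbb}{\mathbb{N}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\yo}{\mathbf{y}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\PSh}{\mathbf{PSh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\El}{El}
\DeclareMathOperator{\cd}{cd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
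\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\title{A Stallings--Swan Theorem for Toposes of Monoid Actions\\ and for Families of Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a locally decidable presheaf topos has cohomological dimension at most one if and only if it contains a tree which maps to a free graph. This extends the Stallings--Swan theorem to all right cancellative monoids. It also proves the conjecture that a group of Bredon cohomological dimension at most one, for an arbitrary family of subgroups, has a tree as its classifying space. We construct a finitely presented monoid showing that cancellativity cannot be omitted.
\end{abstract}

\tableofcontents

\section*{Introduction}

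For a monoid $M$, write $\PSh(M)$ for the topos of right $M$-sets and $\Gamma$ for its global sections functor. Hemelaer and Rogers \cite{HR} translate exactness properties of $\Gamma$ and its adjoints into algebraic properties of $M$. For example, $\Gamma$ preserves epimorphisms exactly when $M$ has a right absorbing element. By a theorem of Laudal \cite{laudal}, this is also the condition for $\PSh(M)$ to have cohomological dimension zero.

The next case, in which the second derived functor of $\Gamma$ vanishes, lies much deeper. For groups the answer is the theorem of Stallings \cite{stallings} and Swan \cite{swan}: a group has cohomological dimension at most one if and only if it acts freely on a tree. The study of the same question for monoids and small categories goes back to Mitchell \cite{mitchell}. Cheng \cite{cheng} treated finite posets, and Novikov \cite{novikov} proved that a monoid of dimension one which is cancellative on both sides embeds in a free group.

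We answer the question for every locally decidable presheaf topos. As is noted in \cite[Section 3.1]{HR}, $\PSh(M)$ is locally decidable precisely when $M$ is right cancellative. For a small category $\Ccal$ the condition is that every morphism be an epimorphism. For such $\Ccal$, with no finiteness assumption, Theorem \ref{thm:main} states that the following are equivalent:
\begin{enumerate}
\item $\PSh(\Ccal)$ has cohomological dimension at most one;
\item every gerbe on $\PSh(\Ccal)$ is neutral;
\item some tree in $\PSh(\Ccal)$ maps to a graph whose vertex and edge objects are free.
\end{enumerate}
For a monoid, the second condition says that every extension of $M$ by a group splits.

Orbit categories of groups satisfy the hypothesis. We deduce in Corollary \ref{cor:bredon} that, for any group $G$ and any family $\Ffrak$ of subgroups, the Bredon cohomological dimension $\cd_\Ffrak G$ is at most one if and only if $G$ acts on a tree so that the subgroups with a fixed vertex are exactly the members of $\Ffrak$. This is a folklore conjecture, discussed by Petrosyan and Prytu{\l}a in \cite{PP}. It was known for the family of finite subgroups by Dunwoody \cite{dunwoody} and for the family of virtually cyclic subgroups by Degrijse \cite{degrijse}. Further cases appear in \cite{PP} and in the work of Grant, Meir and Patchkoria \cite{GMP}. We know of no earlier proof in general.

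The theorem is sharp in two respects. The tree cannot always be taken to be free itself, even for a submonoid of $\Nbb$ (Example \ref{ex:cusp}). Without cancellativity the theorem is false, even for a finitely presented monoid (Theorem \ref{thm:counter}).

The proof builds on the theory of cuts in graphs, although it does not assume the Stallings--Swan theorem. We measure cuts lexicographically, following Bergman \cite{bergman} (see also \cite{dicks}). We select cuts which are not generated by smaller ones, following Dicks and Dunwoody \cite{DD}. For two cuts with different stabilisers we use the corner singled out by Kropholler \cite{kropholler}, and we reduce to a countable problem in the manner of Kaplansky \cite{kaplansky} and Swan. The obstacle absent from the classical setting is that divisibility in $\Ccal$ need not be well-founded in either direction, so one cannot build the tree one stabiliser at a time. We instead show that minimal cuts of all types are nested simultaneously. The vertices of the resulting tree need not be free, but they satisfy the left Ore condition, and this is enough to resolve each of them by a ray.

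Section \ref{sec:bg} collects the background on modules, gerbes and trees. Sections \ref{ssec:thin}--\ref{ssec:descent} prove the main theorem, and Sections \ref{ssec:applications} and \ref{ssec:counter} give the applications and the counterexample. The Conclusion records what remains open.

\section{Background}
\label{sec:bg}

\subsection{Modules and Cohomological Dimension}

Let $\Ccal$ be a non-empty small category. We write presheaves as right actions: $x \in X(c)$ and $u: d \to c$ give $xu \in X(d)$. A presheaf is \textbf{free} if it is a coproduct $\bigsqcup_\lambda \yo(k_\lambda)$ of representables, and we write its elements as $(\lambda,h)$ with $h: c \to k_\lambda$. A presheaf is \textbf{well-supported} if all of its values are non-empty. We say that $x \in X(d)$ \textbf{factors through} $u: d \to c$ if $x \in X(c)u$. In particular, a morphism $h$ factors through $u$ if $h = wu$ for some $w$. The category of elements of $X$ is $\El(X)$, so that $\PSh(\El(X)) \simeq \PSh(\Ccal)/X$. A free presheaf with a map to $X$ is also free over $\El(X)$.

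A \textbf{module} is a presheaf of abelian groups. The projective modules are the summands of the free modules $\Zbb E$, where $E$ is a free presheaf. The derived functors of $\Gamma$ are $H^n(\Ccal,-) = \Ext^n(\Zbb,-)$, and the \textbf{cohomological dimension} $\cd \Ccal$ is the projective dimension of the constant module $\Zbb$. For a well-supported presheaf $V$, or for a non-empty set $V$, put
\[ I(V) = \ker(\Zbb V \to \Zbb). \]
If $V$ is free and well-supported, then $\cd \Ccal \leq 1$ if and only if $I(V)$ is projective.

\subsection{Trees and Gerbes}

A \textbf{graph} in $\PSh(\Ccal)$ consists of presheaves $W$ of vertices and $E$ of edges, with source and target morphisms $E \rightrightarrows W$. It is \textbf{free} if $W$ and $E$ are free. It is a \textbf{tree} if its value at each object is a non-empty tree. Paths may traverse edges in either direction. For a tree, the boundary map identifies $\Zbb E$ with $I(W)$.

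A \textbf{gerbe} \cite{giraud} is a small category $\Gcal$ fibred in groupoids over $\Ccal$, with non-empty connected fibres. A \textbf{section over} a presheaf $X$ is a functor $a: \El(X) \to \Gcal$ over $\Ccal$. Sections over free presheaves always exist. The gerbe is \textbf{neutral} if it has a section over $1$.

Given a section $a$ over $X$, the arrows $a(x) \to a(y)$ in the fibres of $\Gcal$ form a presheaf of groupoids with objects $X$ and with non-empty hom-sets. A \textbf{descent datum} for $a$ on an equivalence relation $R \subseteq X \times X$ is a choice of such arrows for all $(x,y) \in R$, compatible with restriction and composition. Sections over $X$ with a descent datum on $R$ are equivalent to sections over $X/R$. For well-supported $X$, we say that $a$ \textbf{descends} if it has a descent datum on $X \times X$.

\begin{lemma}
\label{lem:transport}
Let $T \to \Phi$ be a morphism from a tree to a graph whose presheaf of edges is free. If $a$ is a section of a gerbe over the vertices of $\Phi$, then its pullback to the vertices of $T$ descends.
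\end{lemma}
\begin{proof}
By freeness we can choose, naturally, an arrow $a(x) \to a(y)$ for each edge $x \to y$ of $\Phi$. Compose these arrows and their inverses along paths in $T$. The result depends only on the endpoints of the path, and so is a descent datum.
\end{proof}

\begin{proposition}
\label{prop:easy}
For any $\Ccal$, the following are equivalent, and they imply $\cd \Ccal \leq 1$.
\begin{enumerate}
\item Every gerbe over $\Ccal$ is neutral.
\item Some tree in $\PSh(\Ccal)$ maps to a free graph.
\end{enumerate}
\end{proposition}
\begin{proof}
($2 \Rightarrow 1$) Apply Lemma \ref{lem:transport}.

($1 \Rightarrow 2$) Take a free well-supported $V$ and adjoin a free generating edge $x \to y$ for all $c$ and all $x,y \in V(c)$. The fundamental groupoids of the resulting free graph $\Phi$ form a gerbe. A section provides base vertices $v_c$ of $\Phi(c)$ and, for $u: d \to c$, homotopy classes of paths $t_u$ from $v_d$ to $v_cu$, compatible with composition. Let $T(c)$ be the universal cover of $\Phi(c)$, whose vertices are the classes of paths starting at $v_c$. Restrict such a path along $u$ and prefix it with $t_u$. This makes $T$ a tree in $\PSh(\Ccal)$ mapping to $\Phi$.

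Finally, $T \to \Phi$ gives maps of chain complexes $C_*(T) \to C_*(\Phi) \to \Zbb$ whose composite is a quasi-isomorphism. Thus $\Zbb$ is a retract, in the derived category, of a complex of projectives in degrees $0$ and $1$, and $\Ext^2(\Zbb,-) = 0$.
\end{proof}

We call $\Ccal$ \textbf{arboreal} if it satisfies these two conditions.

Two functions $f,f': X \to \{0,1\}$ on a set \textbf{cross} if $(f,f')$ takes all four values. We use the following standard construction; see \cite{dunwoody} or \cite[Section II.1]{DD}.

\begin{fact}
\label{fact:dual}
Let $(f_e)_{e \in E}$ be non-constant $\{0,1\}$-valued functions on a non-empty set $X$. Suppose that they define distinct partitions, that no two cross, and that any two points are separated by only finitely many of them. Put $\iota(x) = (f_e(x))_{e \in E}$. Let $W$ be the set of $w \in \{0,1\}^E$ which differ from each $\iota(x)$ in finitely many coordinates, and which agree on any two given coordinates with some $\iota(x)$. Then for each $e$ exactly one pair of elements of $W$ differs at $e$ alone. These pairs are the edges of a tree with vertex set $W$, the \textbf{dual tree}. The path between two vertices consists of the edges at which they differ.
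\end{fact}

\subsection{Local Decidability and Tops}

Call $\Ccal$ \textbf{epic} if all of its morphisms are epimorphisms. This says that free presheaves have injective restriction maps, and is equivalent to local decidability of $\PSh(\Ccal)$. If $\Ccal$ is epic then so is each $\El(X)$. In an epic category both factors of an invertible composite are invertible, since a split monomorphism is invertible.

Assume that $\Ccal$ is epic, and write $H_k$ for the automorphism group of an object $k$. The \textbf{top} of a module $A$ is the quotient module given by
\[ \overline{A}(k) = A(k) \Big/ \sum_{u: k \to l \text{ non-invertible}} A(l)u. \]
The functor $A \mapsto \overline{A}$ is right exact. The group $\overline{\Zbb X}(k)$ has as a basis the \textbf{primitive} elements of $X(k)$, those which factor through no non-invertible morphism. If $X$ is free then $H_k$ permutes them freely. Hence $\overline{P}(k)$ is a projective $\Zbb H_k$-module whenever $P$ is projective.

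A \textbf{cosieve} on $c$ is a set $S$ of morphisms out of $c$ closed under postcomposition. For a module $A$, let $A_S \subseteq A(c)$ be the sum of the subgroups $A(k)h$ for $h: c \to k$ in $S$.

\begin{lemma}
\label{lem:nakayama}
Let $\theta: P \to P'$ be a morphism of projective modules with $\overline{\theta}$ injective. Then $\theta^{-1}(P'_S) = P_S$ for every cosieve $S$. In particular, taking $S = \varnothing$, $\theta$ is injective.
\end{lemma}
\begin{proof}
Write $P$ as a summand of a free module $F$. Then $P_S = P(c) \cap F_S$, and $F_S$ is spanned by the $(\lambda,h)$ with $h \in S$. Let $a \in P(c) \setminus P_S$, and let $S'$ be the cosieve generated by $S$ and the finitely many morphisms occurring in $a$. Preorder morphisms out of $c$ by $h \leq wh$. Among the morphisms occurring in $a$ and not lying in $S$, choose a minimal one $h: c \to k$. It is minimal in $S'$, so
\[ S'' = S' \setminus \{ih : i \text{ invertible}\} \]
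is a cosieve containing $S$, and $a \in P_{S'} \setminus P_{S''}$.

Restriction along $h$ induces a natural map $\overline{A}(k) \to A_{S'}/A_{S''}$. Since $h$ is an epimorphism, this map is bijective for free $A$, and hence for projective $A$. Injectivity of $\overline{\theta}$ now gives $\theta(a) \notin P'_{S''}$, so $\theta(a) \notin P'_S$.
\end{proof}

\begin{lemma}
\label{lem:finite}
Let a non-trivial finite group $L$ act on a non-empty set $U$, with $I(U)$ a projective $\Zbb L$-module. Then $L$ has exactly one fixed point.
\end{lemma}
\begin{proof}
For a subgroup of prime order $p$, the Tate cohomology of $I(U)$ vanishes, so $\widehat{H}^0(\Zbb U) \cong \Zbb/p$. Thus such a subgroup has exactly one fixed point. A non-trivial element commutes with its powers of prime order, so it too has exactly one fixed point. Counting non-trivial elements by their fixed points gives $|L|-1 = \sum_O (|L|-|O|)$, where $O$ runs over the non-free orbits. Each term is at least $|L|/2$. So there is just one such orbit, and it is a point.
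\end{proof}

\section{Toposes of Dimension One}

In Sections \ref{ssec:thin}--\ref{ssec:torsion}, $\Ccal$ is a skeletal epic category and $V$ is a well-supported presheaf, \emph{not necessarily free}, such that $I = I(V)$ is projective and countably generated. We shall map $V$ to a tree with free edges.

\subsection{Derivations and Thin Walls}
\label{ssec:thin}

\begin{definition}
Let $O$ be a presheaf with injective restriction maps. A \textbf{potential} on $O$ is an integer-valued function $f(h,x)$, defined for $h \in O(c)$ and $x \in V(c)$, such that:
\begin{enumerate}[label=(P\arabic*)]
\item $f(hu,xu) = f(h,x)$ for every $u: d \to c$;
\item if $h \in O(d)$ does not factor through $u: d \to c$, then $f(h,-)$ is constant on $V(c)u$;
\item for $x,y \in V(c)$, only finitely many $h$ have $f(h,x) \neq f(h,y)$.
\end{enumerate}
A \textbf{wall of type $k$} is a $\{0,1\}$-valued potential on $\yo(k)$.
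\end{definition}

A potential defines a morphism of modules
\[ df: I \to \Zbb O, \qquad df(y-x) = \sum_h \big(f(h,y)-f(h,x)\big)\,h. \]
Any integer-valued function of finitely many potentials on $O$ is again a potential. Put $\Der(k) = \Hom(I,\Zbb\yo(k))$, a left $\Zbb H_k$-module by postcomposition. Every $\varphi \in \Der(k)$ has the form $df$: choose $z \in V(k)$ and set
\begin{equation}
\label{eq:potential}
f(h,x) = \text{the coefficient of $h$ in } \varphi(x - zh).
\end{equation}

List all pairs $x_\beta,y_\beta \in V(c_\beta)$, over all objects and allowing repetitions, by the ordinals $\beta$ below an infinite ordinal $\kappa$. Put $s_\beta = y_\beta - x_\beta$. We arrange that the $s_n$ with $n < \omega$ generate $I$. The \textbf{norm} of $\varphi \in \Der(k)$ is the element $\norm{\varphi}$ of $\Zbb^\kappa$ whose value at $\beta$ is the sum of the absolute values of the coefficients of $\varphi(s_\beta)$. It is $H_k$-invariant. We abbreviate $\norm{df}$ to $\norm{f}$.

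The lexicographic order $\preceq$ makes $\Zbb^\kappa$ a totally ordered group, and a pointwise inequality implies the lexicographic one. A pointwise finite sum of elements $\succeq 0$ is $\succeq 0$, as one sees at the first coordinate where some term is non-zero.

\begin{definition}
Let $\Nfrak_n \subseteq \Der(k)$ consist of those $\varphi$ for which $\varphi(s_j)$ has zero image in the top of $\Zbb\yo(k)$ for all $j<n$. A $\Zbb H_k$-submodule $\Nfrak \subseteq \Der(k)$ is \textbf{open} if it contains $\Nfrak_n$ for some $n<\omega$. A wall $f$ of type $k$ is \textbf{thin for} an open submodule $\Nfrak$ if $df$ is an element of $\Der(k) \setminus \Nfrak$ of least norm. It is \textbf{thin} if this holds for some open $\Nfrak$.
\end{definition}

If $f$ is thin for $\Nfrak$, then so are $1-f$ and the translates $(h,x) \mapsto f(gh,x)$ for $g \in H_k$. An open submodule contains every $\varphi$ with $\overline{\varphi} = 0$. Hence for a thin wall $f$ the function $f(1_k,-)$ is non-constant.

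\begin{lemma}
\label{lem:exists}
There is a thin wall for every proper open submodule $\Nfrak \subset \Der(k)$.
\end{lemma}
\begin{proof}
Fix $n$ with $\Nfrak_n \subseteq \Nfrak$. Define sets $X_\alpha$ for $\alpha \leq \kappa$ as follows. Let $X_0 = \Der(k) \setminus \Nfrak$. Let $m_\beta$ be the least value of $\norm{\varphi}(\beta)$ on $X_\beta$, and let $X_{\beta+1} \subseteq X_\beta$ be the set where it is attained. Take intersections at limits. We show inductively that $X_\alpha \neq \varnothing$. For a limit $\alpha$ it is enough to find $\psi \notin \Nfrak$ with
\begin{equation}
\label{eq:bound}
\norm{\psi}(\beta) \leq m_\beta \quad \text{for all } \beta<\alpha,
\end{equation}
since then $\psi \in X_\beta$ for all $\beta \leq \alpha$ by induction.

Choose $\varphi_\beta \in X_\beta$ for $\beta<\alpha$, and an ultrafilter $\Ucal$ on $\alpha$ containing the final segments. Let $(g_\beta)$ be any family in $H_k$. Each $a \in I(c)$ is a finite sum of elements $\pm s_ju$ with $j<\omega$, so the $\ell^1$-norm of $g_\beta\varphi_\beta(a)$ is bounded on a final segment. The coefficientwise limit along $\Ucal$ therefore exists and has finite support. It is additive in $a$, and it is natural because restriction in $\yo(k)$ is injective. So $\lim_\Ucal g_\beta\varphi_\beta$ belongs to $\Der(k)$, and it satisfies \eqref{eq:bound}. We must choose $(g_\beta)$ so that it avoids $\Nfrak$.

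The images of $\varphi(s_0),\dots,\varphi(s_{n-1})$ in the top define a $\Zbb H_k$-linear map $\pi: \Der(k) \to (\Zbb H_k)^n$ with kernel $\Nfrak_n$. Write $b_0,\dots,b_{n-1}$ for the standard basis. For $\Ucal$-almost all $\beta$ we have
\[ \pi(\varphi_\beta) = \sum_{r=1}^R \varepsilon_r\, g_{\beta,r}\, b_{j_r}, \qquad g_{\beta,r} \in H_k, \]
where $R$, the signs $\varepsilon_r$ and the indices $j_r$ do not depend on $\beta$. Call $r$ and $r'$ equivalent if $g_{\beta,r}^{-1}g_{\beta,r'}$ is constant on a set in $\Ucal$. For one $r$ in each class put $\psi_r = \lim_\Ucal g_{\beta,r}^{-1}\varphi_\beta$. The terms surviving in $\pi(\psi_r)$ are exactly those in the class of $r$. Thus $\varphi_\beta - \sum_r g_{\beta,r}\psi_r \in \Nfrak_n$ for almost all $\beta$, the sum being over the chosen representatives. Some $\psi_r$ therefore lies outside $\Nfrak$.

Now take $\varphi = df \in X_\kappa$. For $j \in \Zbb$ let $f_j$ be the wall which equals $1$ where $f \geq j$. We have pointwise finite sums $\varphi = \sum_j df_j$ and $\norm{\varphi} = \sum_j \norm{f_j}$. Almost all $df_j$ vanish on $s_0,\dots,s_{n-1}$, so $\varphi$ differs from a finite subsum by an element of $\Nfrak_n$. Hence some $df_j \notin \Nfrak$, and this $f_j$ is thin for $\Nfrak$.
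\end{proof}

\subsection{Corners and Nesting}

\begin{proposition}
\label{prop:nested}
Let $f$ and $f'$ be thin walls of types $k$ and $k'$. For any $h_0: c_0 \to k$ and $h_0': c_0 \to k'$, the functions $f(h_0,-)$ and $f'(h_0',-)$ on $V(c_0)$ do not cross.
\end{proposition}
\begin{proof}
Let the walls be thin for $\Nfrak$ and $\Nfrak'$ respectively, and suppose that the functions cross.

\emph{Case 1: each of $h_0,h_0'$ factors through the other.} Then $k=k'$, and after translating $f'$ we may assume $h_0=h_0'$. For $i,j \in \{0,1\}$, let the corner $q_{ij}$ be the wall which equals $1$ where $f=i$ and $f'=j$. For opposite corners we have the pointwise inequality $\norm{q_{ij}} + \norm{q_{1-i,1-j}} \leq \norm{f}+\norm{f'}$. It is strict at a pair of points joining the other two corners, so
\begin{equation}
\label{eq:submodular}
\norm{q_{ij}} + \norm{q_{1-i,1-j}} \prec \norm{f}+\norm{f'}.
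\end{equation}
Let $A$ and $A'$ be the sets of $(i,j)$ with $dq_{ij} \notin \Nfrak$ and $dq_{ij} \notin \Nfrak'$ respectively. As $dq_{i0}+dq_{i1} = \pm df$, the set $A$ meets each row, and likewise $A'$ meets each column. By \eqref{eq:submodular} and thinness, no element of $A$ is opposite an element of $A'$. So $A$ contains no column, and must contain two opposite corners. Then \eqref{eq:submodular} gives $\norm{f} \prec \norm{f'}$. By symmetry $\norm{f'} \prec \norm{f}$, a contradiction.

\emph{Case 2: $h_0$ does not factor through $h_0'$.} Up to symmetry this is the only other case. Let $O$ be the connected component of $(h_0,h_0')$ in $\yo(k) \times \yo(k')$. An equation $h'=wh$ or $h=wh'$ is preserved and reflected by restriction, so it holds throughout $O$ or nowhere in $O$. Thus $h$ factors through $h'$ for no $(h,h') \in O$, and one of the following holds:
\begin{enumerate}[label=(\alph*)]
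\item $h'$ factors through $h$ for no $(h,h') \in O$;
\item $O = \{(h,wh)\} \cong \yo(k)$ for some $w: k \to k'$.
\end{enumerate}
Choose $z \in V(k)$ and $z' \in V(k')$. By (P1), $f(h,z'h')$ is constant on $O$. Replacing $f$ by $1-f$ if necessary, assume that it is $0$. In case (a), arrange likewise that $f'(h',zh)=0$ on $O$. For $(h,h') \in O$ define
\[ Q(h,h',x) = f(h,x)f'(h',x), \]
and put
\[ \rho(h,x) = \sum_{h' : (h,h') \in O} Q(h,h',x), \qquad \rho'(h',x) = \sum_{h : (h,h') \in O} Q(h,h',x). \]
The second sum is finite by (P3), since $Q(h,h',x)=1$ implies $f(h,x) \neq f(h,z'h')$. The first is finite for the same reason in case (a), and has one term in case (b).

We claim that $Q$ is a potential on $O$. Condition (P1) is clear. Condition (P3) follows from (P3) for $f$ and $f'$ and the finiteness of the two sums. For (P2), suppose that $(h,h') \in O(d)$ does not factor through $u: d \to c$. Since $O$ is a component, $h$ and $h'$ do not both factor through $u$. If neither does, both factors of $Q$ are constant on $V(c)u$. If only $h'$ does, then $f(h,-)$ is constant on $V(c)u$, which contains $z'h'$, so $Q$ vanishes there. The remaining possibility occurs only in case (a), where it is symmetric.

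It follows that $\rho'$ is a potential: it is obtained by \eqref{eq:potential} from the composite of $dQ$ with $\Zbb O \to \Zbb\yo(k')$. The same applies to $\rho$ in case (a). In case (b), $\rho = Q$, and replacing $f'$ by $1-f'$ exchanges $Q$ and $f-Q$. Since $df \notin \Nfrak$, we may assume in this case that $d(f-Q) \notin \Nfrak$.

For $j \geq 1$, let $f_j$ be the wall which equals $f$ where $\rho<j$ and $0$ elsewhere. Define $f_j'$ similarly from $f'$ and $\rho'$. No $(h,h') \in O$ has $h'$ invertible, so $df_j'$ and $df'$ induce the same map on tops, and $df_j' \notin \Nfrak'$. Similarly $df_j \notin \Nfrak$ in case (a). This also holds in case (b), where $f_1 = f-Q$ and $f_j=f$ for $j \geq 2$. By thinness,
\begin{equation}
\label{eq:competitors}
\norm{f_j}-\norm{f} \succeq 0 \quad\text{and}\quad \norm{f_j'}-\norm{f'} \succeq 0 \qquad \text{for all } j \geq 1.
\end{equation}

Fix $\beta$, write $\Delta f(h) = f(h,y_\beta)-f(h,x_\beta)$, and use the same notation for the other potentials. Since $\rho$ vanishes wherever $f$ does,
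\[ \sum_{j \geq 1} \big(|\Delta f_j(h)| - |\Delta f(h)|\big) =
\begin{cases} \phantom{-}|\Delta\rho(h)| & \text{if } \Delta f(h)=0,\\ -|\Delta\rho(h)| & \text{if } \Delta f(h) \neq 0. \end{cases} \]
Only finitely many $(h,j)$ give a non-zero term. Moreover, $|\Delta\rho(h)|$ is at most the number of $h'$ with $\Delta Q(h,h') \neq 0$, with equality when $\Delta f(h) \neq 0$. Let $\eta(\beta)$ count the pairs $(h,h') \in O(c_\beta)$ with $\Delta Q(h,h') \neq 0$, with sign $+1$ if $\Delta f(h)=0$ and sign $-1$ otherwise. Summing over $h$ gives the pointwise inequality
\[ \sum_{j \geq 1}\big(\norm{f_j}-\norm{f}\big) \leq \eta. \]
So $\eta \succeq 0$ by \eqref{eq:competitors}. Defining $\eta'$ with $f'$ in place of $f$, we likewise get $\eta' \succeq 0$.

If $\Delta Q(h,h') \neq 0$, then at least one of $\Delta f(h)$ and $\Delta f'(h')$ is non-zero. The pair $(h,h')$ contributes $-2$ to $\eta(\beta)+\eta'(\beta)$ if both are non-zero, and $0$ otherwise. Hence $\eta+\eta' \leq 0$ pointwise. By crossing, there is a pair of points in $V(c_0)$ at which $(f(h_0,-),f'(h_0',-))$ takes the values $(0,0)$ and $(1,1)$, and there the inequality is strict. Thus $\eta+\eta' \prec 0$, a contradiction.
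\end{proof}

\subsection{Torsion and Free Edges}
\label{ssec:torsion}

Call a family of walls $(f_\lambda)$, of types $k_\lambda$, \textbf{summable} if each $s_n$ with $n<\omega$ is killed by all but finitely many $df_\lambda$. Such a family defines a morphism $\theta = (df_\lambda): I \to \Zbb E$, where $E = \bigsqcup_\lambda \yo(k_\lambda)$.

\begin{lemma}
\label{lem:split}
There is a summable family of thin walls for which $\overline{\theta}$ is split injective.
\end{lemma}
\begin{proof}
Let $F = \bigoplus_{i<\omega}\Zbb\yo(c_i)$ and let $\partial: F \to I$ send the $i$th generator to $s_i$. Choose a section $\sigma$ of $\partial$, with components $\sigma_i \in \Der(c_i)$. Let $n(i)$ be the largest $n \leq i$ such that $\sigma_i(s_j)=0$ for all $j<n$. Each $\sigma(s_j)$ has finitely many non-zero components, so $n(i) \to \infty$.

Fix $i$. Let $\Nfrak \subseteq \Der(c_i)$ be generated by $\Nfrak_{i+1}$ and by those $df$, with $f$ thin, which kill $s_j$ for all $j<n(i)$. If $\sigma_i \notin \Nfrak$, Lemma \ref{lem:exists} gives a thin wall $f$ for $\Nfrak$, and $\norm{f} \preceq \norm{\sigma_i}$. Then $df$ kills $s_j$ for $j<n(i)$, so $df \in \Nfrak$, which is absurd. Hence $\sigma_i$ is congruent modulo $\Nfrak_{i+1}$ to a finite sum $\sigma_i'$ of such elements $df$.

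The walls occurring in these sums, for all $i$, form a summable family because $n(i) \to \infty$. The morphism $\sigma' = (\sigma_i'): I \to F$ factors through the associated $\theta$. On tops, $\sigma_i$ and $\sigma_i'$ agree at $s_j$ whenever $j \leq i$. So the endomorphism $\overline{\partial\sigma'}-1$ of $\overline{I}$ sends the class of $s_j$ into the submodule generated by the classes of the $s_i$ with $i<j$. It is locally nilpotent, and therefore $\overline{\partial\sigma'}$ is invertible. Thus $\overline{\theta}$ has a left inverse.
\end{proof}

Some of these walls may be repeated, or be invariant under a finite group. We now discard them.

\begin{proposition}
\label{prop:tree}
There are a tree with vertices $W$ and free edges $E$, and a morphism $V \to W$, with the following properties. The restriction maps of $W$ are injective. For the induced map $\theta: I \to I(W) \cong \Zbb E$, each $\overline{\theta}(k)$ is injective and its cokernel is a free $\Zbb H_k$-module.
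\end{proposition}
\begin{proof}
Start with the family $(f_\lambda)$ of Lemma \ref{lem:split}, and fix $k$. Let $U$ be the quotient of $V(k)$ obtained by collapsing each subset $V(l)u$, for $u: k \to l$ non-invertible. Then $\overline{I}(k) = I(U)$ is a projective $\Zbb H_k$-module. By Lemma \ref{lem:finite}, every non-trivial finite subgroup of $H_k$ has a unique fixed point in $U$.

By (P2), the functions $f_\lambda(g,-)$ with $k_\lambda=k$ and $g \in H_k$ factor through $U$. They are non-constant, no two cross by Proposition \ref{prop:nested}, and two points are separated for only finitely many $(\lambda,g)$. In particular each partition of $U$ arises from only finitely many $(\lambda,g)$. Let $\tau$ be the dual tree of the resulting set of partitions, with vertex set $U'$. Since $f_\lambda(g,x) = f_\lambda(1,xg^{-1})$, the group $H_k$ acts on $\tau$ with finite setwise edge stabilisers. It inverts no edge, since finite subgroups fix a vertex.

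The split injection of Lemma \ref{lem:split} factors equivariantly through $I(U) \to I(U')$. So $U \subseteq U'$, and the cokernel $\Zbb[U' \setminus U]$ embeds in $I(U')$, the module of $1$-chains of $\tau$. A non-zero $1$-chain has finite stabiliser. Hence so does every vertex outside $U$.

Call an edge of $\tau$ \emph{singular} if its stabiliser is non-trivial. For $v \in U$ put $r(v)=v$. For $v \notin U$ with non-trivial stabiliser, let $r(v)$ be the point of $U$ fixed by that stabiliser; the path from $v$ to $r(v)$ consists of singular edges. The two ends of a singular edge have the same image under $r$, namely the fixed point in $U$ of the edge stabiliser. Collapsing the singular edges therefore gives a tree in which $U$ still embeds, and in which $H_k$ acts freely on the edges and on the vertices outside $U$.

For every $k$, retain one wall $f_\lambda$ for each orbit of non-singular edges and discard the others. Let $E$ and $\theta$ be associated with the retained family. The primitive elements of $E(k)$ are the edges of the collapsed tree. Thus $\overline{\theta}(k)$ is the inclusion of $I(U)$ in its $1$-chains, which has free cokernel.

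For $e=(\lambda,h) \in E(c)$ put $f_e = f_\lambda(h,-)$, a function on $V(c)$ which is non-constant on $V(k_\lambda)h$. Suppose that $e'=(\lambda',h')$ gives the same partition. By (P2), each of $h,h'$ factors through the other, so $h'=gh$ with $g$ invertible. Then $f_\lambda(1,-)$ and $f_{\lambda'}(g,-)$ give the same partition, which forces $\lambda=\lambda'$ and $g=1$. By Proposition \ref{prop:nested} and summability, Fact \ref{fact:dual} now gives a tree with vertices $W(c)$ and edges $E(c)$, and a map $\iota: V(c) \to W(c)$. Orient each edge from the value $0$ to the value $1$.

For $w \in W(c)$ and $u: d \to c$, define $wu$ to have the value $w(e)$ at $eu$, and to agree with $\iota(xu)$ outside $E(c)u$. Here $x \in V(c)$ is arbitrary; the choice is immaterial by (P2). Then $wu \in W(d)$, since any two of its coordinates are realised by a point of $V(c)u$. These restriction maps are injective and functorial, they commute with $\iota$, and they carry the edge $e$ to the edge $eu$. The map $I \to \Zbb E$ induced by $\iota$ is $\theta$.
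\end{proof}

\subsection{The Left Ore Condition and Rays}

A category satisfies the \textbf{left Ore condition} if for any $h,h'$ with a common domain there are $u,u'$ with $uh=u'h'$. Call an object \textbf{maximal} if every morphism out of it is invertible. For directed sets, the next result amounts to a case of Mitchell's theorem \cite{mitchell2} relating dimension to cofinality.

\begin{proposition}
\label{prop:ore}
Let $\Dcal$ be a connected epic category which satisfies the left Ore condition and has $\cd \Dcal \leq 1$. Suppose that maximal objects have no non-trivial automorphisms. Then $\Dcal$ is arboreal.
\end{proposition}
\begin{proof}
Suppose first that $k$ is maximal. Any two objects are joined by a cospan, so every object maps to $k$. The Ore condition and the triviality of $H_k$ make this map unique. So $1 = \yo(k)$ is a free tree with no edges. From now on assume that there is no maximal object. Then no element $(\lambda,h)$ of a free presheaf factors through every morphism: it does not factor through $th$ for $t$ non-invertible.

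\emph{Step 1: an infinite set at each object.} Let $Y$ be free and well-supported. Choose a free presheaf $E$ and maps $\sigma: I(Y) \to \Zbb E$ and $\partial: \Zbb E \to I(Y)$ with $\partial\sigma=1$. For $y \in Y(c)$ and $e \in E(c)$, choose $h: c \to k$ through which $e$ does not factor, and $y' \in Y(k)$. Let $\gamma_y(e)$ be the coefficient of $e$ in $\sigma(y'h-y)$. Replacing $y'h$ by $y''uh$ changes $\sigma(y'h-y)$ by an element of $\Zbb E(k)h$. So, by the Ore condition, $\gamma_y(e)$ is independent of the choices. Regarding $\gamma_y$ as a possibly infinite formal sum, the definition gives
\[ \gamma_y - \gamma_{y_1} = \sigma(y_1-y) \quad (y,y_1 \in Y(c)), \qquad \gamma_{yu} = \gamma_y u. \]

If one $\gamma_y$ had finite support, all would, by connectedness. Then $z_c = y + \partial\gamma_y \in \Zbb Y(c)$ would be independent of $y$, have augmentation $1$, and satisfy $z_c = z_kh$ for every $h: c \to k$. An element of its support would factor through every $h$, which is impossible.

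Choose one $y \in Y(c)$ for each $c$, and let $S_c \subseteq E(c)$ be the infinite support of $\gamma_y$. Restriction along $u: d \to c$ gives a bijection between cofinite subsets of $S_c$ and $S_d$. In particular,
\begin{equation}
\label{eq:cofinal}
\text{for each } h: c \to k, \text{ all but finitely many elements of } S_c \text{ factor through } h.
\end{equation}

\emph{Step 2: monodromy.} Bijections between cofinite subsets, taken up to agreement on a cofinite subset, form a groupoid. So $c \mapsto S_c$ extends to a contravariant functor on the fundamental groupoid $\Pi$ of $\Dcal$. For an arrow $g$ of $\Pi$, choose a zigzag representing it, and let $\alpha_g$ be the resulting bijection between cofinite subsets. It has two properties, the second because $\Dcal$ is epic.
\begin{enumerate}[label=(\roman*)]
\item It sends $(\lambda,h)$ to an element $(\lambda,h')$ with $[h']=[h]g$ in $\Pi$.
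\item It preserves and reflects every equation $h_2=wh_1$ between the morphisms underlying two elements of its domain.
\end{enumerate}
Fix an object $o$, and put $S=S_o$ and $G=\Pi(o,o)$. For any $G$-module $A$, the map $H^2(G,A) \to H^2(\Dcal,A)$ is injective, since $BG$ is obtained from $B\Dcal$ by attaching cells of dimension at least $3$. Thus $\cd G \leq 1$, and $G$ is torsion-free.

Let $1 \neq g \in G$. By (i), the partial bijection $\alpha_g$ of $S$ has no cycles. Suppose it has a bi-infinite orbit $(\lambda,h_n)_{n \in \Zbb}$. By \eqref{eq:cofinal}, for large $n$ we have $h_n=wh_0$ and $h_{-n}=w'h_0$ with $w,w'$ non-invertible. By (ii), $h_0=w'h_n=w'wh_0$, so $w'w=1$, a contradiction. Every orbit therefore meets the complement of the domain or of the range of $\alpha_g$, and there are only finitely many orbits.

Now let $g_1,\dots,g_m$ lie in distinct cosets $g_i\langle g \rangle$. For $e$ in the domain of every $\alpha_{g_i}$, the elements $\alpha_{g_i}(e)$ lie in distinct orbits of $\alpha_g$, by (i). So $\langle g \rangle$ has finite index. A torsion-free virtually cyclic group is cyclic, and we conclude that $G$ is trivial or infinite cyclic.

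\emph{Step 3: a ray in a free graph.} We construct a free graph $\Phi$, a functor $\deg: \Dcal \to \Zbb$, and for each $c$ a directed path in $\Phi(c)$ with edges $p^c_n$, defined for all large $n$, such that
\begin{equation}
\label{eq:ray}
p^c_n\,u = p^d_{n+\deg u} \qquad \text{for each } u: d \to c \text{ and all large } n.
\end{equation}

If $G$ is trivial, use \eqref{eq:cofinal} to choose distinct elements of $S$ whose underlying morphisms $h_n: o \to k_n$ satisfy $h_{n+1}=w_nh_n$. Transport them to $S_c$ to obtain $h^c_n: c \to k_n$ for large $n$. Let $\Phi$ have $\bigsqcup_n \yo(k_n)$ as both vertices and edges, the edge $(n,h)$ running from $(n,h)$ to $(n+1,w_nh)$. By (ii), we can take $p^c_n=(n,h^c_n)$ and $\deg=0$.

If $G$ is infinite cyclic, then for one of its two generators $g$ the map $\alpha_g$ has an infinite forward orbit, with underlying morphisms $h_n: o \to k$ for $n \geq 0$. By \eqref{eq:cofinal} there are $m,w,w'$ with $h_m=wh_0$ and $h_{m+1}=w'h_0$. By (ii), $h_{n+m}=wh_n$ and $h_{n+m+1}=w'h_n$ for all $n$. Choose $t_c \in \Pi(c,o)$, transport the $h_n$ along $t_c$ to obtain $h^c_n$, and define $\deg$ by $t_c[u]=g^{\deg u}t_d$. Let $\Phi$ have $\yo(k)$ as both vertices and edges, the edge $h$ running from $wh$ to $w'h$. For large $n$ we have $w'h^c_n=wh^c_{n+1}$, so we can take $p^c_n=h^c_n$.

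\emph{Step 4: the tree.} Let the vertices of $T(c)$ be the directed paths $(p_n)_{n \geq N}$ in $\Phi(c)$, for any $N \in \Zbb$, with $p_n=p^c_n$ for large $n$. Draw an edge from $(p_n)_{n \geq N}$ to $(p_n)_{n \geq N+1}$. Each vertex has one outgoing edge, which increases $N$, and any two vertices have a common truncation. So $T(c)$ is a tree. By \eqref{eq:ray}, restricting along $u$ and shifting indices by $\deg u$ makes $T$ a tree in $\PSh(\Dcal)$. Taking the first vertex and the first edge of a path defines a morphism $T \to \Phi$.
\end{proof}

\subsection{Descent and the Main Theorem}
\label{ssec:descent}

\begin{proposition}
\label{prop:countable}
Let $\Ccal$ be epic, and let $V$ be a well-supported presheaf with $I=I(V)$ projective and countably generated. Then every section of a gerbe over $V$ descends.
\end{proposition}
\begin{proof}
We may assume that $\Ccal$ is skeletal. Take $W$, $E$ and $\theta$ from Proposition \ref{prop:tree}. By Lemma \ref{lem:nakayama}, $\theta$ is injective, so we can regard $V$ as a subpresheaf of $W$.

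The complement $W'=W \setminus V$ is also a subpresheaf. Indeed, suppose that $w \in W(c)$ and $wu \in V(d)$, and choose $x \in V(c)$. Then $(w-x)u$ lies in both $I(d)$ and $\Zbb E(c)u$. By Lemma \ref{lem:nakayama}, applied to the cosieve generated by $u$, it lies in $I(c)u$. Restriction in $\Zbb E$ is injective, so $w-x \in I(c)$ and $w \in V(c)$. We thus have a projective resolution
\begin{equation}
\label{eq:resolution}
0 \longrightarrow I \xrightarrow{\ \theta\ } \Zbb E \longrightarrow \Zbb W' \longrightarrow 0.
\end{equation}

Let $X$ be a connected component of $W'$. We check that $\El(X)$ satisfies the hypotheses of Proposition \ref{prop:ore}. Take a surjection $Y \to X$ from a free presheaf, and put $P=\ker(\Zbb Y \to \Zbb X)$. Since $\Zbb X$ is a summand of $\Zbb W'$, the module $P$ is projective by \eqref{eq:resolution}. The kernel of $\overline{P} \to \overline{\Zbb Y}$ is the first left derived functor of the top, evaluated at $\Zbb X$. It vanishes because $\overline{\theta}$ is injective.

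\emph{The Ore condition.} Suppose that $xh=x'h'$, where $x \in X(k)$ and $x' \in X(k')$. Lift $x,x'$ to $y,y'$ in $Y$. By Lemma \ref{lem:nakayama} for $P \to \Zbb Y$, we have $yh-y'h' \in P(k)h+P(k')h'$. So $(y-a)h=(y'-a')h'$ for some $a \in P(k)$ and $a' \in P(k')$. This element maps to $xh$ in $\Zbb X$, so its support contains an element $y_1h=y_1'h'$ of $Y$ lying over $xh$. Restriction in $X$ is injective, so $y_1$ and $y_1'$ lie over $x$ and $x'$. They belong to the same representable summand of $Y$, say $y_1=(\mu,u)$ and $y_1'=(\mu,u')$. If $x''$ is the image in $X$ of its generator, then $x=x''u$, $x'=x''u'$ and $uh=u'h'$, as required.

\emph{The dimension.} We have $P(c)=\bigoplus_{x \in X(c)} I(Y_x)$, where $Y_x$ is the fibre over $x$. Choose a surjection from a free $\El(X)$-module onto the module $x \mapsto I(Y_x)$. After summing over $x$, it splits as a map of $\Ccal$-modules. The diagonal components of a splitting are natural, since distinct elements of $X(c)$ have distinct restrictions. So $x \mapsto I(Y_x)$ is projective, and $\cd \El(X) \leq 1$.

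\emph{Maximal objects.} These are the primitive elements of $X$. The primitive elements of $W'(k)$ span a permutation module isomorphic to the cokernel of $\overline{\theta}(k)$, which is free over $\Zbb H_k$. Their stabilisers are therefore trivial.

So $\El(X)$ is arboreal, and every gerbe over $\Ccal$ has a section over $X$. Consequently any section over $V$ extends to $W = V \sqcup W'$. The extension descends by Lemma \ref{lem:transport}, applied to the identity of our tree. Restrict its descent datum to $V \times V$.
\end{proof}

\begin{theorem}[Conditions for $\PSh(\Ccal)$ to have dimension at most one]
\label{thm:main}
Let $\Ccal$ be a small category in which every morphism is an epimorphism. The following are equivalent.
\begin{enumerate}
\item $\cd \Ccal \leq 1$.
\item Every gerbe over $\Ccal$ is neutral.
\item Some tree in $\PSh(\Ccal)$ maps to a free graph.
\end{enumerate}
\end{theorem}
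\begin{proof}
($2 \Leftrightarrow 3 \Rightarrow 1$) This is Proposition \ref{prop:easy}.

($1 \Rightarrow 2$) Take a free graph $\Phi$ with non-empty connected values, with vertices $V$ and edges $E=\bigsqcup_{\lambda \in \Lambda}\yo(k_\lambda)$. The boundary map $\partial: \Zbb E \to I(V)$ has a section $\sigma$. For each generating edge $\lambda$, choose a path $p_\lambda$ in $\Phi(k_\lambda)$ which has the same endpoints as $\lambda$ and whose $1$-chain is $\sigma\partial\lambda$. This is possible because in a connected graph every cycle is represented by a loop at any given vertex.

Call a subset $\Lambda' \subseteq \Lambda$ \emph{closed} if the paths $p_\lambda$ with $\lambda \in \Lambda'$ use only edges generated by $\Lambda'$. Unions of closed subsets are closed, and each generator lies in a countable closed subset. So $\Lambda$ is the last term of a continuous well-ordered chain of closed subsets $\Lambda_\alpha$, with $\Lambda_0=\varnothing$ and each $\Lambda_{\alpha+1} \setminus \Lambda_\alpha$ countable. Let $\Phi_\alpha$ be the subgraph with all the vertices and with the edges generated by $\Lambda_\alpha$. Let $R_\alpha$ be the relation on $V$ of being connected in $\Phi_\alpha$.

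Given a gerbe, choose a section $a$ over $V$. We construct compatible descent data for $a$ on the $R_\alpha$, taking unions at limits. The last of these shows that the gerbe is neutral.

For the successor step, put $B=V/R_{\alpha+1}$, and regard $V'=V/R_\alpha$ as a well-supported presheaf on the epic category $\El(B)$. An element $b \in B(c)$ is a component of $\Phi_{\alpha+1}(c)$. Let $F(b)$ be the group of $1$-chains of that component modulo those in $\Phi_\alpha$. Then $F$ is a countably generated free $\El(B)$-module, and $\partial$ induces a surjection $F \to I(V')$. Since $\Lambda_\alpha$ and $\Lambda_{\alpha+1}$ are closed, $\sigma\partial$ preserves the $1$-chains of $\Phi_\alpha$ and those of each component of $\Phi_{\alpha+1}(c)$. So $\sigma$ induces a section of this surjection, and $I(V')$ is projective and countably generated.

The descent datum on $R_\alpha$ gives a section over $V'$. By Proposition \ref{prop:countable}, applied to the pullback of the gerbe to $\El(B)$, this section has a descent datum on $V' \times_B V'$. Its pullback to $R_{\alpha+1}$ extends the given descent datum on $R_\alpha$.
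\end{proof}

\subsection{Monoids and Families of Subgroups}
\label{ssec:applications}

An \textbf{extension of a monoid $M$ by a group $K$} is a surjective homomorphism $\pi: \widetilde{M} \to M$ such that $K=\pi^{-1}(1)$ acts freely and transitively on each fibre by right multiplication. This is the same as a gerbe over $M$ with one object, and every gerbe over $M$ is equivalent to one of these. It is neutral exactly when $\pi$ has a homomorphic section. Theorem \ref{thm:main} therefore specialises as follows.

\begin{corollary}[Conditions for $\PSh(M)$ to have dimension at most one]
\label{cor:monoid}
For a right cancellative monoid $M$, the following are equivalent.
\begin{enumerate}
\item $\cd M \leq 1$.
\item Every extension of $M$ by a group splits.
\item $M$ acts on a tree which maps equivariantly to a graph whose vertices and edges are free right $M$-sets.
\end{enumerate}
\end{corollary}

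\begin{remark}
If $M$ is a group, the tree in (3) is itself free, and we recover the Stallings--Swan theorem. We also recover Novikov's theorem \cite{novikov}. Let $T \to \Phi$ be as in (3), and fix a vertex $t$ of $T$. The path from $tm$ to $t$ projects to a loop in the quotient graph $\Phi/M$, and this defines a homomorphism from $M$ to the free group $\pi_1(\Phi/M)$. If $M$ is also left cancellative, then $\Phi \to \Phi/M$ is locally injective and so preserves reduced paths. Moreover, the vertices $tm$ then have distinct images in $\Phi$. The homomorphism is therefore injective.
\end{remark}

\begin{example}[The tree need not be free]
\label{ex:cusp}
Let $M=\{0,2,3,4,\dots\}$ under addition. It acts on the ray with vertex set $\Nbb$. Let $\Phi$ have $M$ as both vertices and edges, the edge $m$ running from $m+2$ to $m+3$. The map $n \mapsto n+4$ on vertices sends the ray into $\Phi$, so $\cd M \leq 1$.

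Suppose there were a free tree $T$ in $\PSh(M)$. Then $T \otimes_M \Zbb$ is a directed union of copies of $T$, and hence is a tree with a free $\Zbb$-action. The subtree $T$ meets each orbit of vertices in a translate of $M$. So for some vertex $v$ on the axis, $T$ contains $v$ and $v+2$ but not the vertex $v+1$ between them, which is absurd. Projective $M$-sets are free, so the geometric dimension of $M$ in the sense of Gray and Steinberg \cite{GS} is greater than one.
\end{example}

A \textbf{family} $\Ffrak$ of subgroups of a group $G$ is a non-empty collection closed under conjugation and under taking subgroups. The \textbf{orbit category} $\mathcal{O}_\Ffrak$ consists of the $G$-sets $G/L$ with $L \in \Ffrak$ and the equivariant maps between them. The \textbf{Bredon cohomological dimension} is $\cd_\Ffrak G = \cd \mathcal{O}_\Ffrak$.

\begin{corollary}[Conditions for Bredon dimension at most one]
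\label{cor:bredon}
For any group $G$ and any family $\Ffrak$ of subgroups, the following are equivalent.
\begin{enumerate}
\item $\cd_\Ffrak G \leq 1$.
\item $G$ acts without inversions on a tree, in such a way that a subgroup fixes a vertex if and only if it belongs to $\Ffrak$. That is, the classifying space $E_\Ffrak G$ has a model of dimension at most one.
\end{enumerate}
\end{corollary}
\begin{proof}
($2 \Rightarrow 1$) If $T$ is such a tree, then $G/L \mapsto T^L$ is a free tree in $\PSh(\mathcal{O}_\Ffrak)$.

($1 \Rightarrow 2$) Maps between orbits are surjective, so $\mathcal{O}_\Ffrak$ is epic. Take $T \to \Phi$ from Theorem \ref{thm:main}. Evaluation at $G/1$ gives an equivariant map from a $G$-tree to a $G$-graph. The value of $\yo(G/L)$ at $G/1$ is $G/L$, so all stabilisers of $\Phi(G/1)$ lie in $\Ffrak$. Hence so do those of $T(G/1)$. Conversely, each $L \in \Ffrak$ fixes the non-empty image of $T(G/L) \to T(G/1)$.
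\end{proof}

\begin{remark}
The least dimension of a model for $E_\Ffrak G$ lies between $\cd_\Ffrak G$ and $\max(3,\cd_\Ffrak G)$ by \cite{LM}. By \cite{laudal}, both dimensions vanish exactly when $G \in \Ffrak$. So they can differ only when the cohomological dimension is $2$ and the geometric dimension is $3$. Brady, Leary and Nucinkis \cite{BLN} showed that this case occurs.
\end{remark}

\subsection{Failure without Cancellativity}
\label{ssec:counter}

Let all subscripts range over $\{0,1\}$, and write $\bar{k}=1-k$. Consider the monoid
\[ N = \langle\, x_{ij} \mid x_{0j}x_{jk} = x_{1j}x_{jk} \,\rangle, \]
and the right $N$-set $V$ with one generator $a$ and the relations
\begin{equation}
\label{eq:relations}
ax_{01} = ax_{10}, \qquad ax_{11}x_{0k} = ax_{00}x_{1k}.
\end{equation}
Make $M=N \sqcup V$ a monoid, using the multiplication of $N$, its action on $V$, and the rule $mv=v$ for $m \in M$ and $v \in V$. It is finitely presented: add $x_{ij}a=a=aa$ to the relations above. Put
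\[ p=ax_{00}, \qquad q=ax_{01}=ax_{10}, \qquad r=ax_{11}. \]
The sequence of second subscripts of a word is an invariant of its class in $N$, which we call its \emph{pattern}. Each relation of $N$ changes one letter, subject to a condition on the next letter only. Deleting the first letter of a word is therefore well defined on $N$, and $N$ is left cancellative.

\begin{lemma}
\label{lem:pattern}
If $n,n' \in N$ have the same pattern and $an=an'$, then $n=n'$.
\end{lemma}
\begin{proof}
Define an operation $*$ on words. It fixes $1$, $x_{00}$ and $x_{11}$, it exchanges $x_{01}$ and $x_{10}$, and on longer words it is given by
\[ (x_{ik}x_{kl}w)^* = x_{k\bar{k}}x_{kl}w, \qquad (x_{k\bar{k}}x_{kl}w)^* = x_{\bar{k}k}x_{kl}w, \qquad (x_{\bar{k}\bar{k}}x_{kl}w)^* = x_{kk}x_{\bar{k}l}w. \]
This operation is well defined on $N$. That is clear for a relation changing the first letter or a letter of $w$. A relation can change the second letter only if $w$ begins with some $x_{lm}$. In that case the first subscripts of the first two letters can be changed at will, both in the word and in its image. The class of the image then depends only on $w$ and on the pattern of the word.

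By inspection, $*$ is an involution of $N$, and it changes the pattern of each element that it moves. Every right translate of a relation in \eqref{eq:relations} has the form $an=an^*$. So $an=an'$ implies $n' \in \{n,n^*\}$, and the result follows.
\end{proof}

\begin{theorem}
\label{thm:counter}
The finitely presented monoid $M$ has $\cd M \leq 1$, but some extension of $M$ by a group does not split.
\end{theorem}
\begin{proof}
Put $\xi=a-p+q-r$, and let $\delta_j=x_{0j}-x_{1j} \in \Zbb N$, so that $\delta_jx_{jk}=0$. The relations of $N$ give $\xi x_{0k}=(a-r)x_{0k}$ and $\xi x_{1k}=(a-p)x_{1k}$. Hence $\xi\delta_0=p-q$ and $\xi\delta_1=q-r$ by \eqref{eq:relations}. It follows that $ax_{ij}-a=\xi d_{ij}$, where
\[ d_{00}=\delta_1-1, \qquad d_{01}=d_{10}=\delta_1-\delta_0-1, \qquad d_{11}=-\delta_0-1. \]
So $\xi$ generates $I(V)$ over $\Zbb N$.

Since $d_{0j}-d_{1j}=\delta_j$, the formula $z \diamond x_{ij}=zx_{ij}+d_{ij}$ defines a right action of $N$ on the set $\Zbb N$. The element $0$ satisfies the relations \eqref{eq:relations}, because $d_{01}=d_{10}$ and
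\[ d_{11}x_{0k}+d_{0k} = d_{0k}-x_{0k} = d_{1k}-x_{1k} = d_{00}x_{1k}+d_{1k}. \]
So $a \mapsto 0$ extends to an equivariant map $V \to \Zbb N$. This induces a $\Zbb N$-linear map $I(V) \to \Zbb N$, which sends $\xi$ to $-d_{00}+d_{10}-d_{11}=1$. Thus $I(V) \cong \Zbb N$.

As a right $\Zbb M$-module, $I(V)$ is therefore $\Zbb N$ with the elements of $V$ acting as zero. The projective module $(1-a)\Zbb M$ has the same description, its basis being the $n-an$ for $n \in N$. Since $\Zbb V=a\Zbb M$ is also projective, $\cd M \leq 1$.

Now put $u=x_{00}$. We claim that
\begin{equation}
\label{eq:immersion}
mu=m'u \ \text{ and } \ zm=zm' \quad \Longrightarrow \quad m=m' \qquad (m,m',z \in M).
\end{equation}
By the first equation, $m$ and $m'$ both lie in $V$ or both lie in $N$. In the former case $m=zm=zm'=m'$. In the latter case they have the same pattern. Write $az=an$ with $n \in N$. Then $nm=nm'$ by Lemma \ref{lem:pattern}, and so $m=m'$.

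In a free graph $\Phi$, the source and target of an edge $(\lambda,m)$ each have the form $(\mu,zm)$, with $\mu$ and $z$ independent of $m$. By \eqref{eq:immersion}, two distinct edges with the same image under $u$ have distinct sources and distinct targets. So $u$ carries reduced paths in $\Phi$ to reduced paths.

Suppose that a tree $T$ maps to $\Phi$, and let $t$ be a vertex of $T$ with image $(\mu,z)$. The path from $tp$ to $tq$ maps to a path $\ell$ from $(\mu,p)$ to $(\mu,q)$. We have $p \neq q$ by Lemma \ref{lem:pattern}, so the reduction of $\ell$ is non-empty, and hence so is that of $\ell u$. But $pu=qu$, so $\ell u$ is the image of a loop in $T$ and is null-homotopic. This contradiction shows that $M$ is not arboreal.
\end{proof}

\section{Conclusion}

Table \ref{table:summary} collects the results.

\begin{table}[ht]
\caption{Consequences of cohomological dimension at most one}
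\label{table:summary}
\begin{tabularx}{\linewidth}{Xlll}
\toprule
Category & Gerbes are neutral & A free tree exists & Reference \\
\midrule
Group & always & always & \cite{stallings,swan} \\
Orbit category & always & always & Cor.~\ref{cor:bredon} \\
Right cancellative monoid & always & not always & Cor.~\ref{cor:monoid}, Ex.~\ref{ex:cusp} \\
Arbitrary monoid & not always & not always & Thm.~\ref{thm:counter} \\
\bottomrule
\end{tabularx}
\end{table}

\subsection{Remaining Cases}

We have not characterised all monoids of cohomological dimension one, and Theorem \ref{thm:counter} shows that such a characterisation must take a different form. The monoid constructed there is cancellative on neither side. We do not know whether Corollary \ref{cor:monoid} holds for left cancellative monoids, which are those for which $\PSh(M)$ is an \'etendue \cite[Section 3.1]{HR}. Our method does not apply to them: when restriction in a free presheaf is not injective, the restriction of a wall can be a sum of several walls, and corners are no longer available.

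\subsection{Other Coefficients and Other Toposes}

Dunwoody's theorem \cite{dunwoody} for groups allows an arbitrary non-zero coefficient ring, at the cost of finite stabilisers. A corresponding version of Theorem \ref{thm:main} would have to keep the singular edges which we collapsed in Proposition \ref{prop:tree}. One can also ask whether conditions (1) and (2) of Theorem \ref{thm:main} are equivalent in every locally decidable Grothendieck topos. Our proof relies on projective modules throughout, so this would need a different argument.

\end{document}
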